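\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tet}{Tet}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\Si}{\Sigma}
\newcommand{\G}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\e}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\begin{document}
\title[On the number of embedded minimal surfaces]{On the number of embedded minimal surfaces in a hyperbolic 3-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the compact embedded minimal surfaces in a negatively curved $3$-manifold, in all genera at once. A surface $\Si$ counts as $(-1)^{\ind\Si}\delta^{\chi(\Si)}$, and a stable surface $F$ with multiplicity $m$ counts as $U_m(\delta)^{\chi(F)}$, where $U_m$ is a Chebyshev polynomial. We prove that the resulting series is a deformation invariant, and that for hyperbolic manifolds with non-empty convex boundary it is a Turaev--Viro state sum at a generic value of the quantum parameter.
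\end{abstract}
\maketitle

\section{Introduction}

How much of the collection of minimal surfaces in a Riemannian $3$-manifold is dictated by topology? The classical answers produce one surface at a time. W. Meeks, L. Simon and S.T. Yau \cite{MSY} realized incompressible surfaces by stable minimal surfaces. D. Ketover, Y. Liokumovich and A. Song \cite{KLS}, settling a conjecture of J. Pitts and J.H. Rubinstein, realized strongly irreducible Heegaard surfaces by minimal surfaces of index at most one. Both results hold up to a one-sided alternative. Here we give an answer involving all embedded minimal surfaces, of every genus and index: an exact formula for their signed number.

The model for such a formula comes from the degree theory of F. Tomi and A. Tromba \cite{TT} and of B. White.

\begin{thm}[White \cite{W89}, Hoffman--White {\cite[\S3]{HW}}]\label{ball}
Let $N$ be a strictly mean convex Riemannian $3$-ball containing no closed minimal surface, and let $\G\subset\partial N$ be a generic multicurve. The sum of $(-1)^{\ind\Si}$ over the embedded minimal surfaces of a given topological type bounded by $\G$ is $1$ if the type is a union of disks, and $0$ otherwise.
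\end{thm}

Degree theory needs compactness with multiplicity one (see \cite{W26} for its current form). This fails when a closed stable minimal surface appears during a deformation of the metric, since other minimal surfaces can collapse onto multiples of it. We show that there is a universal correction for these multiples.

Let $(N,g)$ be a compact orientable $3$-manifold of negative sectional curvature whose boundary is empty or strictly mean convex. Let $\G\subset\partial N$ be a smooth multicurve; the main case is $\G=\varnothing$. A \emph{configuration} is a finite, possibly empty, collection of disjoint connected compact embedded minimal surfaces $\Si_i$ with total boundary $\G$, together with multiplicities $m_i\ge1$. We require $m_i=1$ unless $\Si_i$ is closed and has stable two-sided cover. We call $g$ \emph{bumpy} if no connected embedded minimal surface with boundary in $\G$, and no two-sided cover of a closed one, has a nonzero Jacobi field vanishing on the boundary. Such metrics are generic \cite{W91,W17,W26}. Define the Chebyshev polynomials by $U_0=1$, $U_1=x$ and $U_{m+1}=xU_m-U_{m-1}$, and set
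\begin{equation}\label{Z}
Z(N,g,\G)=\sum_{\text{configurations}}\ \prod_i(-1)^{\ind\Si_i}\,U_{m_i}(\delta)^{\chi(\Si_i)}\ \in\ \Z((\delta^{-1})).
\end{equation}
If there are no closed stable surfaces, the coefficient of $\delta^{j}$ is just the signed number of embedded minimal surfaces of Euler characteristic $j$.

\begin{thm}[Invariance]\label{inv}
For bumpy $g$, only finitely many configurations contribute to each coefficient of \eqref{Z}. The series depends only on the isotopy class of $\G$ and on the path component of $g$ among negatively curved metrics with strictly mean convex boundary.
\end{thm}

Hyperbolic metrics with convex boundary on $N$ form a connected family up to diffeomorphism \cite{Ma}, and are rigid if $N$ is closed. So the count of closed surfaces is a topological invariant of closed and of convex cocompact hyperbolic manifolds. Our main theorem identifies it in the second case.

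\begin{thm}[Minimal surfaces compute Turaev--Viro sums]\label{main}
Let $N$ be a compact connected orientable hyperbolic $3$-manifold with non-empty strictly convex boundary. Then $N$ has a decomposition into handles of index at most $2$ whose Turaev--Viro sum $\langle N,\G\rangle$ converges in $\Z((\delta^{-1}))$ for every $\G$, and
\[
Z(N,g,\G)=\langle N,\G\rangle
\]
for every bumpy metric $g$ in the path component of the hyperbolic metric.
\end{thm}

Turaev--Viro sums are recalled in Section \ref{s:tv}. They are purely combinatorial, and $\delta=q^{1/2}+q^{-1/2}$ in the usual variable. The handle decomposition comes from the distance function to a polyhedral boundary. For example, if the convex core is glued from congruent regular truncated tetrahedra, the theorem reads
\begin{equation}\label{statesum}
Z(N,g,\varnothing)=\sum_{n:\{\text{edges}\}\to\Z_{\ge0}}\ \prod_{\text{edges}}U_{n(e)}(\delta)\prod_{\text{faces}}\Theta(n)^{-1}\prod_{\text{tetrahedra}}\Tet(n).
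\end{equation}
The sum is over admissible colorings, and $\Theta$, $\Tet$ are the theta and tetrahedral coefficients that make up the quantum $6j$-symbols \cite{KL}.

The weights have a heuristic explanation, which the proof does not use. We have $U_m(\delta)=\sum_j(-1)^j\binom{m-j}{j}\delta^{m-2j}$. The binomial coefficient counts the ways of joining $j$ disjoint pairs of adjacent sheets by necks over a single point, and each neck raises the index by one and lowers $\chi$ by two. For one-sided $F$, the second term of $U_2(\delta)^{\chi(F)}$ corresponds to the boundary of a neighborhood of $F$ with one vertical handle, which is the one-sided alternative in \cite{KLS}.

We now describe related work. The pattern of Theorems \ref{inv} and \ref{main} is that of C. Taubes's count of pseudo-holomorphic curves \cite{Ta}, in which multiple covers receive universal weights and the total is a known invariant. Such weights have been studied for closed geodesics by E. Eftekhary \cite{Ef} and for minimal tori in high codimension by N. Bagherifard \cite{Ba}. Min-max theory gives lower bounds, rather than identities, for the number of minimal surfaces of a given genus; see \cite{WZ,CLW}. The sums of V. Turaev and O. Viro \cite{TV} were studied away from roots of unity by C. Frohman and J. Kania-Bartoszynska \cite{FK}, who indexed their terms by surfaces carried by a spine. For cusped manifolds their series is the 3D index \cite{DGG,GV}, which S. Garoufalidis, C. Hodgson, N. Hoffman and J.H. Rubinstein expressed through normal surfaces \cite{GHHR}. Embedded surfaces also underlie the categorified theory of \cite{HRW}. Theorem \ref{main} turns the analogy between normal and minimal surfaces into an equation. We know of no earlier result that equates these series with a count of closed minimal surfaces.

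Here is an outline of the proof. We never analyze how minimal surfaces collapse. Instead we add to the equation a small non-local force that pushes nearly coincident sheets apart. This restores compactness and defines a degree $\D$ for every metric considered. We then show that $\D$ obeys the handle rules defining Turaev--Viro sums. In a thin handle we pin the sheets of the surface so that the equations on the two sides decouple exactly. Necks are kept away from the cut by the monotonicity formula in a $1$-handle, and by a small rotational force in a $2$-handle. The unknown local factors are then determined by linear algebra from Theorem \ref{ball}. The $2$-handle rule, applied near a stable surface, gives the Chebyshev weights.

Area bounds must survive these deformations. The key observation is that a hyperbolic domain whose boundary has mean curvature greater than $-2$ can be made mean convex by a conformal factor mild enough for Gauss--Bonnet to apply. A convex hyperbolic manifold can be shrunk to nothing through such domains.

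Section \ref{s:tv} contains the skein theory and Section \ref{s:deg} defines $\D$. The gluing rules are stated in Section \ref{s:glue} and proved in Sections \ref{s:disk} and \ref{s:ann}. Theorems \ref{inv} and \ref{main} are proved in Sections \ref{s:local} and \ref{s:main}. Section \ref{s:app} gives examples and discusses what remains open.

\section{Turaev--Viro sums}\label{s:tv}

We write $O(\delta^{-k})$ for a series in $\Z((\delta^{-1}))$ of degree at most $-k$, and $|\G|$ for the number of components of $\G$. If $c$ is a simple closed curve, $c^j$ denotes $j$ parallel copies of it, so that a polynomial in $c$ is a formal combination of multicurves. Consider the following rules for a quantity $\langle N,\G\rangle$ that is linear in $\G$ and multiplicative under disjoint union.

\begin{itemize}
\item[(H0)] If $N$ is a ball, then $\langle N,\G\rangle=\delta^{|\G|}$.
\item[(H1)] Let $N'$ be obtained by cutting $N$ along a disk that meets $\G$ in $2n$ points. For non-crossing matchings $b,c$ of these points, let $\G_{bc}\subset\partial N'$ be $\G$ closed up by $b$ and $c$ in the two copies of the disk. Let $G_{bc}=\delta^{|b\cup c|}$. The matrix $G=\delta^n(I+O(\delta^{-1}))$ is invertible, and
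\[\langle N,\G\rangle=\sum_{b,c}(G^{-1})_{bc}\langle N',\G_{bc}\rangle.\]
If the number of points is odd, then $\langle N,\G\rangle=0$.
\item[(H2)] If $N$ is $N'$ with a $2$-handle attached along a curve $c$ disjoint from $\G$, then
\[\langle N,\G\rangle=\sum_{n\ge0}U_n(\delta)\,\langle N',\G\cup U_n(c)\rangle .\]
\end{itemize}

The \emph{Turaev--Viro sum} of a handle decomposition is the result of removing the handles one at a time by these rules. It \emph{converges} if every series arising from (H2) converges. This is the skein-theoretic form of the state sum \cite{KL,Ro}.

We use three standard facts. First, for a handlebody the result of (H0) and (H1) is independent of the system of disks: it is the Yang--Mills measure of \cite{BFK}. Applied to the complement of the edges of an ideal triangulation, it gives the summand in \eqref{statesum} \cite{KL,Ro}.

Second, let $c$ be a longitude of a solid torus $T$. By (H1), $\langle T,c^{2n}\rangle=\tr(G^{-1}G)$ is the $n$th Catalan number. These are the moments of the semicircle law, so
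\begin{equation}\label{orth}
\big(\langle T,U_i(c)U_j(c)\rangle\big)_{i,j}\ \text{ is the identity matrix.}
\end{equation}

Third, $U_m(c)$ is the closure of the Jones--Wenzl projector on $m$ strands. When exactly two such bundles cross a disk, (H1) cuts and rejoins them with a factor $U_m(\delta)^{-1}$ \cite{KL}. Let $N_Q$ be the orientable interval bundle over a compact surface $Q$ with one boundary curve $c$. Decomposing $Q$ into disks and bands gives
\begin{equation}\label{ibundle}
\langle N_Q,U_m(c)\rangle=U_m(\delta)^{\chi(Q)}.
\end{equation}

\section{A degree for self-repelling surfaces}\label{s:deg}

\subsection{Tame metrics}
The mean curvature $H$ is the sum of the principal curvatures, positive for convex boundaries. Call $g$ \emph{tame} if $\partial N$ is strictly mean convex and $g=e^{\varphi}g_0$, where
\[
\sec_{g_0}<-\tfrac14|d\varphi|_{g_0}^2 .
\]
Negatively curved metrics with strictly mean convex boundary are tame. In the metric $g_0$, the Gauss equation is $K=\sec+\frac14H_0^2-\frac12|\mathring A|^2$, and $g$-minimality means $\vec H_0=(\nabla\varphi)^\perp$. Since $\int|\mathring A|^2$ is conformally invariant, Gauss--Bonnet gives
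\begin{equation}\label{GB}
c\Big(\Area(\Si)+\int_\Si|A|^2\Big)\le-2\pi\chi(\Si)+\int_{\partial\Si}|k|_{g_0}+C\int_\Si|\vec H|^2
\end{equation}
for every compact surface. Here area, $A$ and $\vec H$ refer to $g$. The constants $c,C>0$ depend only on $\|\varphi\|_{C^1}$ and on the margin in the curvature inequality. If $|\vec H|$ is small, then closed components have $\chi<0$, and a lower bound on $\chi$ bounds the area, total curvature and topology.

\subsection{Forces and degree}\label{ss:degree}
Consider compact embedded $C^2$ surfaces $\Si\subset N$, possibly empty, disconnected or non-orientable, that meet $\partial N$ transversally along $\partial\Si=\G$. A \emph{force} assigns to each $\Si$ a Lipschitz normal field $f(\Si)$, continuously in the uniform norm and with locally bounded Lipschitz constant. It may depend on $\Si$ non-locally. A \emph{solution} is a surface with
\[
\vec H+f(\Si)=0 .
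\]
In $C^{2,\alpha}$ charts this is a compact perturbation of a Fredholm equation of index zero. So every compact open subset of the solution set has an integer degree of Leray--Schauder type (cf.\ \cite{ET,W91}).

We recall the construction. Near the given subset, approximate $f(\Si)$ by $X_\Si^\perp$, where $X_\Si$ varies continuously in a finite-dimensional space $E$ of smooth vector fields on $N$. After enlarging $E$, the set
\[
\mathcal M_E=\{(\Si,X): X\in E,\ \vec H+X^\perp=0\}
\]
is a manifold of dimension $\dim E$ near the points where $X=X_\Si$. It is oriented by the determinant line of the linearized operator $L=-\Delta+\cdots$, which is oriented by the path $L+\lambda$, $\lambda\to+\infty$. The degree is the Brouwer degree of $X-X_\Si$ on $\mathcal M_E$.

The degree is additive, multiplicative for independent problems, and invariant in families whose total solution set is compact. A nondegenerate minimal surface near which $f$ vanishes has degree $(-1)^{\ind}$. The \emph{count} of a set of solutions is $\sum_j \deg\{\chi=j\}\,\delta^j$.

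We use two standard facts about compactness.
\begin{itemize}
\item[(C1)] Embedded minimal surfaces with locally bounded area and genus, for smoothly converging metrics, subconverge to a smooth embedded minimal surface with multiplicities. The convergence is smooth away from a discrete set, and smooth everywhere on components of multiplicity one \cite[Theorem 1.1]{W18}. Near a strictly mean convex boundary carrying smoothly converging boundary curves, it is smooth with multiplicity one (\cite[Theorem 3]{W87}, \cite[\S2]{HW}).
\item[(C2)] There is $\e_0>0$ such that, for small $r$, a surface without boundary in $B(z,4r)$, with $\|\vec H\|_{C^{0,1}}\le1$ and $\int|A|^2<\e_0$ there, has $|A|\le1/r$ in $B(z,3r)$. This is the blow-up argument of \cite{CS}.
\end{itemize}
Throughout, $\beta:\R\to[0,1]$ is continuous, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

\subsection{Repulsions}
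A \emph{box} $B$ of size $r$ consists of a ball $B(z,r)$, coordinates $(x,y)\in\R^2\times\R$ on it, and a smooth function $\kappa_B\ge0$ on its tangent $2$-planes, compactly supported among the planes transverse to $\partial_y$. For $p\in\Si$ write $\kappa_B(p)=\kappa_B(T_p\Si)$ and
\[
q_B(p)=\sum_{p'\in\Si,\ x(p')=x(p)}\operatorname{sgn}\big(y(p)-y(p')\big)\,\kappa_B(p').
\]
Let $\psi_B$ be a cutoff equal to $1$ on $B(z,2r)$ and supported in $B(z,3r)$, and put $\beta_B(\Si)=\beta(r\sup_\Si\psi_B|A|)$. A \emph{repulsion} is a force
\[
f(\Si)=\mu\sum_B\beta_B(\Si)\,\kappa_B\arctan(q_B)\,\partial_y^\perp ,
\]
summed over finitely many boxes, with a small amplitude $\mu>0$. A box exerts no force if it sees a single graph, or if the curvature near it is large. For surfaces of bounded area, $\|f\|_{C^{0,1}}\le C\mu$.

Fix a compact family of metrics with strictly mean convex boundary, a compact family of multicurves, and a bound
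\begin{equation}\label{Lambda}
\Area(\Si)+\int_\Si|A|^2\le\Lambda .
\end{equation}
Let $Y\subset N$ be a closed set, possibly empty, with a neighborhood that contains no closed minimal surface. Closed minimal surfaces avoid a collar of $\partial N$ and have diameter bounded below. So there are a compact set $N_0\subset N\setminus(\partial N\cup Y)$ and $d>0$ such that each closed minimal surface contains a connected subset of $N_0$ of diameter $d$.

Take $r$ so small that $10r<\operatorname{dist}(N_0,\partial N\cup Y)$ and every such subset contains more than $\Lambda/\e_0$ points at mutual distance at least $10r$. A repulsion is \emph{fine} if its boxes have such a size $r$ and are centered in $N_0$, and if every $2$-plane over $N_0$ has $\kappa_B>0$ for some $B$. It then vanishes near $Y$.

\begin{lemma}\label{compact}
For a fine repulsion of small amplitude, the solutions satisfying \eqref{Lambda} form a compact set, uniformly over the family. The same holds uniformly for convex combinations of two such repulsions.
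\end{lemma}

\begin{proof}
Take a sequence of solutions, and pass to a subsequence along which the data and the numbers $\beta_B$ converge. Near a point where the curvature blows up, all boxes are eventually switched off, so the surfaces are minimal there and (C1) applies. By (C2) we may assume that there are finitely many such points. The surfaces are also minimal near $\partial N$. Elsewhere the sheets converge in $C^{2,\alpha}$.

Let $u_1<u_2$ be two sheets whose limits touch, written as graphs, and let $v=u_2-u_1$. In a box acting on them, moving from one sheet to the other along a line $x=\text{const}$ changes $q_B$ by at least the sum of the two values of $\kappa_B$, with the sign of the change in $y$. Moreover $q_B$ is bounded when $\beta_B>0$, and the force is uniformly Lipschitz along each sheet. Subtracting the two equations gives
\[
a^{jk}v_{jk}\le C(v+|\nabla v|)-c\mu\sum_B\beta_B\kappa_B^2
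\]
with $a^{jk}$ uniformly elliptic. This passes to the limit. By the strong maximum principle the limit sheets coincide, and every $\beta_B\kappa_B$ vanishes on them.

The limit is therefore an embedded surface with multiplicities. A component $F$ of multiplicity at least two is closed by (C1), and it is minimal because no force acts on it. By fineness, $F$ contains more than $\Lambda/\e_0$ points lying in boxes with $\kappa_B>0$ whose balls $B(z,4r)$ are disjoint. By (C2), one of these boxes has $\beta_B=1$ along a subsequence. This is a contradiction. So the multiplicity is one, and by (C1) there are no blow-up points. In a convex combination, at least one of the two repulsions has a positive coefficient in the limit, and the same proof applies.
\end{proof}

Now let $g$ be tame and fix $k$. By \eqref{GB}, all solutions with $\chi\ge-k$ for small forces satisfy a bound \eqref{Lambda}. Define the terms of degree at least $-k$ of
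\[
\D(N,g,\G)\in\Z((\delta^{-1}))
\]
as the count of these solutions for a fine repulsion of small amplitude. By Lemma \ref{compact}, $\D$ is independent of the repulsion. It is constant under isotopies of $\G$ and along paths of tame metrics, meaning paths of pairs $(g_0,\varphi)$.

\section{Gluing: statements and tools}\label{s:glue}

\subsection{Admissible domains}
An \emph{admissible domain} is a compact orientable hyperbolic $3$-manifold $(\Om,g_0)$ with smooth boundary of mean curvature $H>-2$. The functions $\varphi$ with $|d\varphi|<2$ on $\Om$ and $H+\partial_\nu\varphi>0$ on $\partial\Om$ form a non-empty convex set. For each of them $e^\varphi g_0$ is tame. So $\D(\Om,\G)$ is well defined, and is constant in families of admissible domains. For a small convex ball it satisfies (H0), by Theorem \ref{ball}.

We will need to round corners. Call a function \emph{$2$-convex} at a point if its Hessian has positive trace on every $2$-plane. Let $h=\max h_i$ for a locally finite family of smooth functions, and call $h_i$ \emph{active} where it equals $h$. Put $h_\eta=\eta\log\sum e^{h_i/\eta}$. Inactive functions contribute exponentially little, so they may be cut off, and the construction can be localized.

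\begin{lemma}\label{round}
Suppose that on a compact set the active functions have nonzero gradients and level sets with $H>-2$, and that no two active gradients point in opposite directions. Then for small $\eta$, at each point of this set, either $h_\eta$ is $2$-convex, or $dh_\eta\ne0$ and its level set has $H>-2$.
\end{lemma}

\begin{proof}
With the probability weights $\lambda_i=e^{(h_i-h_\eta)/\eta}$ we have
\[
dh_\eta=\sum\lambda_i\,dh_i,\qquad \nabla^2h_\eta=\sum\lambda_i\nabla^2h_i+\frac1\eta\sum\lambda_i\,(dh_i-dh_\eta)^2 .
\]
Take $\eta\to0$ and converging points at which $h_\eta$ is not $2$-convex. The gradients of positive limiting weight have the same projection to some $2$-plane, so they lie on an affine line. By hypothesis their mean is then nonzero.

If the trace of the last term on the tangent plane of the level set tends to infinity, so does $H$. Otherwise those gradients are all normal to the level set, and they point the same way. Then $\liminf H$ is at least a weighted average of the mean curvatures of the active level sets.
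\end{proof}

Suppose that a domain is locally of the form $\{h\le0\}$, that its faces have $H>-2$, and that at each boundary point some direction increases all active functions. Then its rounding $\{h_\eta\le0\}$ is admissible. This works in compact families, and preserves a margin in the inequality $H>-2$. The same proof preserves strict mean convexity. We round such corners without further comment.

\subsection{The two gluing rules}

\begin{prop}\label{disk}
Let $\Om_s$ be a family of domains that is smooth and admissible away from a point $p$, and equal to $\{h\le s\}$ near $p$. Suppose that $h$ is $2$-convex at $p$ and has there a nondegenerate critical point of index one, with $h(p)=0$. Then for small $s>0$, $\D$ satisfies {\rm(H1)} with $N=\Om_s$ and $N'=\Om_{-s}$.
\end{prop}

Near a totally geodesic plane we use polar coordinates $(\rho,\theta)$ on the plane and the signed distance $y$ from it. Given $\rho_0$, fix a smooth radial function $\zeta$ with $\zeta(0)<0$ that increases, with positive derivative, until it reaches the value $1$ at $\rho_0/2$, and is constant afterwards.

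\begin{prop}\label{annulus}
Let $\Om_\e$, for small $\e>0$, be a family of admissible domains with $H$ uniformly greater than $-2$, equal to the slab $\{|y|\le\e\}$ over $\{\rho\le\rho_0\}$. Suppose that $\G$ avoids the slab and has uniformly bounded total curvature. Let $\Om'_\e$ be obtained by replacing the slab with $\{|y|\le\e\zeta\}$, and let $c$ be the rim of the resulting hole. Then $\D$ satisfies {\rm(H2)} with $N=\Om_\e$ and $N'=\Om_\e'$, and the series converges.

More precisely, fix $k$ and $n$. For small $\e$, each solution in $\Om_\e$ with $\chi\ge-k$ is close in the slab, as a varifold, to an integer multiple of the middle disk. The count of those with multiplicity $n$ is $U_n(\delta)\D(\Om'_\e,\G\cup U_n(c))+O(\delta^{-k})$.
\end{prop}

\subsection{Pinning}\label{ss:pin}
Both proofs use the following force. A \emph{window} $W$ is a round annulus in a hyperbolic plane, or a union of flat annular sectors. It is divided into two halves by a middle circle or middle arcs. Suppose that near $W$ the surface is a union of graphs $u$ over $W$ of small $C^{1,\alpha}$ norm. Over sectors, $u$ vanishes on the straight sides, and we use odd reflection across them. The Dirichlet problem for minimal graphs over $W$, or over a half of $W$, has a unique small solution and obeys the maximum principle.

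Fix a sheet $u$, a small height $a$ (zero for sectors), and a strength $s\in[0,1]$. Let $v^0$ be the minimal graph with the boundary values of $u$. We will specify a function $w$ on the middle curve, depending only on $s$, $a$ and $u|_{\partial W}$, with $w=v^0$ for $s=0$ and $w=a$ for $s=1$. Let $v$ be minimal on each half, equal to $u$ on $\partial W$ and to $w$ in the middle. With a radial cutoff $\xi$ equal to $1$ near the middle and to $0$ near the two ends, put
\[
\tilde u=(1-\xi)v+\xi\big(sa+(1-s)v^0\big).
\]
The \emph{pinning force} is the one that turns the equation over $W$ into $H(u)=H(\tilde u)$. It is smooth, vanishes near the ends, and vanishes identically for $s=0$. By uniqueness, this equation is equivalent to $u=\tilde u$.

We let $s$ depend continuously on $\Si$, positive only when $\Si$ is graphical with bounded curvature near $W$, and we use repulsions that vanish near $W$. Then Lemma \ref{compact} still holds, provided that the functions $\tilde u$ of different sheets have disjoint graphs inside $W$ whenever $s>0$, even if their boundary values touch. Indeed, the pinning is switched off near blow-up points, and a multiple component of the limit cannot cross a window of positive limiting strength.

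If $s=1$, then $\tilde u=a$ near the middle, and each half of $\tilde u$ depends only on the values of $u$ at its own end. We may then cut along the middle. The \emph{cut problem} concerns surfaces with fixed additional boundary on the middle curves at the heights $a$, with the same equation on each half-window. For sectors, we round the corners inside the flat part. Its solutions correspond bijectively to those of the uncut problem.

\begin{lemma}\label{cut}
Suppose that $s=1$ near a compact open set of solutions, and that all other forces vanish on $W$. Then cutting does not change the degree.
\end{lemma}

\begin{proof}
The pinning force is smooth in $u$, so we may include it in the Fredholm part of the equation. The linearized Dirichlet problem on $W$ is solvable, so we may take the fields in $E$ supported outside $W$. Then $\mathcal M_E$ and the map $X-X_\Si$ are the same for the two problems.

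It remains to compare orientations. Let $\psi\ge0$ vanish exactly on $W$. For every $\lambda\ge0$, the two operators $L+\lambda\psi$ have the same kernel and cokernel. For large $\lambda$ both are invertible, and they remain so if we multiply the linearized pinning term by a factor in $[0,1]$ or add a non-negative constant. For otherwise, normalized kernel elements would be bounded in $H^1$ as $\lambda\to\infty$. Their limit would be a nonzero function supported in $W$. It would have zero boundary values, so the pinning term would vanish on it, contradicting the strict stability of $W$. Hence the path $L+\lambda\psi$ induces the orientation of Section \ref{ss:degree} in both problems.
\end{proof}

Suppose that cutting separates the manifold into pieces, with forces that depend only on their own piece. Then the count is a product. To form the count of a piece, we use the degree for those Euler characteristics whose solution set is compact, and $0$ for the others. This convention is harmless: a compact product either has an empty factor or has only compact factors.

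\section{Gluing I: cutting along a disk}\label{s:disk}

We prove Proposition \ref{disk}. If $\G$ meets the disk in an odd number of points, it bounds no surface. So suppose that there are $2n$ points.

\subsection{A thin cone}
We shrink the handle in the manner of \cite{LM}. Use ball model coordinates $z=(x,t)\in\R^2\times\R$ centered at $p$. We may choose $\varphi$ so that $e^\varphi g_0$ is Euclidean near $p$. After a small change, $h=A_1x_1^2+A_2x_2^2-Bt^2$ near $p$, where $0<B<A_1\le A_2$.

Fix a small $t_1$. Choose a smooth even convex function $r_0$, vanishing on some interval $[-t_0,t_0]$, with $(r_0^2)''<2$ and $r_0(t_1)^2>Bt_1^2/A_1$. Let $r_1>0$ be smooth, convex and equal to $|t|$ for $|t|\ge1$. For small $\omega$ and $\e$ put $r(t)=r_0(t)+\omega\e\, r_1(t/\e)$. Then $|x|^2-r(t)^2$ is $2$-convex.

Fix a small $s>0$. Over $|t|\le t_1$, intersect $\Om_s$ with $\{|x|^2\le r(t)^2+\lambda\}$ and decrease $\lambda$ to $0$. Nothing changes near $|t|=t_1$, and the direction $x$ increases both defining functions. This deforms $\Om_s$ through admissible domains to a domain $N$ that agrees, for $\e\le t\le t_0$, with the cone
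\[
\mathcal C=\{|x|\le\omega t\}.
\]

Let $\mathbb B$ be this segment of the cone. Let $N'$ be obtained by cutting $N$ and including a copy of $\mathbb B$ on each side. It deforms through admissible domains to $\Om_{-s}$: slide its end $\{t=t_0\}$ down to $\{t=-\e\}$, increase $\lambda$, and then lower $s$ to $-s$.

Choose $2n$ points on the unit circle such that distinct non-crossing matchings have distinct total chord lengths. This is a generic condition, since the lengths are distinct analytic functions of the positions. Let $\G$ run along the corresponding meridians of the handle, which are rays in $\mathcal C$. Close it up by matchings on the ends of $N'$ and $\mathbb B$. The total curvature of all these curves is bounded independently of $\omega$ and $\e$.

Fix $k$. By \eqref{GB}, solutions with $\chi\ge-k$ in these three manifolds obey a bound \eqref{Lambda} independent of $\omega$ and $\e$, provided that the repulsion is small and the pinning force has $L^2$ norm at most $1$.

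\subsection{Entire solutions}
A \emph{state} is the union of flat sectors spanning the rays according to a non-crossing matching $a$. Let $\ell(a)$ be the length of its link in the unit sphere. For small $\omega$,
\begin{equation}\label{gap}
|\ell(a)-\ell(b)|\ge c\,\omega\qquad\text{if }a\ne b.
\end{equation}
The window of a state is its part in $\{\frac12\le|z|\le2\}$. We pin with $w=(1-s)v^0$.

\begin{lemma}\label{liouville}
Let $\omega$ be small in terms of $\Lambda$, and let $\tau$ be small in terms of $\omega$. Let $S\subset\mathcal C\setminus\{0\}$ be properly embedded and bounded by the rays, with bounded area ratios and $\int_S|A|^2\le\Lambda$. Suppose either that $S$ is minimal, or that it is $\tau$-close in $C^2$ to a state on $\{\frac14\le|z|\le4\}$ and solves the pinned equation with some strength. Then $S$ is a state.
\end{lemma}

\begin{proof}
No properly embedded minimal surface in $\mathcal C\setminus\{0\}$ has empty boundary. If one contained a point at height $t_*$, the $2$-convex function $|x|^2-\frac12(t-t_*)^2$ would have an interior maximum on it. So by (C1), all limits below have multiplicity one.

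Let $J=|z^\perp|/|z|$ and $\Phi(R)=R^{-1}\int_{S\cap\{|z|=R\}}\big|\nabla|z|\big|$. The boundary is radial, so the first variation formula for $z/|z|^2$ gives
\begin{equation}\label{mono}
\Phi(R_2)-\Phi(R_1)=2\int_{R_1<|z|<R_2}\frac{J^2}{|z|^2}+O(\tau).
\end{equation}
The error comes only from the window. It follows that subsequential blow-ups and blow-downs of $S$ are states $a$ and $b$, that $J\to0$ at both ends, and that
\[
\ell(b)-\ell(a)=2\int_S J^2/|z|^2+O(\tau).
\]

The field $V=(x,0)/t^2$ satisfies $\dv_SV\ge(1-2\omega)/t^2$ and $|V|\le\omega/t$. Also $J=0$ on the rays, and $|\nabla J|\le|A|+J/t$. Integrating $\dv_S(J^2V)$ gives
\[
(1-4\omega)\int_S\frac{J^2}{t^2}\le2\omega\int_S\frac{J|A|}{t}+O(\tau),
\qquad\text{hence}\qquad\int_S\frac{J^2}{|z|^2}\le C\omega^2\Lambda+O(\tau).
\]
By \eqref{gap}, $a=b$. Therefore $\int J^2/|z|^2=O(\tau)$. If $S$ is minimal there is no error term, so $S$ is a cone and we are done.

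In the pinned case, compactness as $\tau\to0$ shows that $S$ is $C^1$-close to a state at every scale. So $S$ is a union of graphs $u$ over the entire sectors of one state. Let $l$ be a linear function that is positive on such a sector. Then $|u|/l\to0$ at both ends. Inside the window, $|\tilde u|/l$ is at most the maximum of $|u|/l$ on the two ends of the window. So a positive maximum of $|u|/l$ would be attained at a point near which $u$ is minimal. This contradicts the strong maximum principle, since $u=0$ on the rays. Thus $u=0$.
\end{proof}

\subsection{Proof of Proposition \ref{disk}}
Fix $\omega$ and $\tau$ as in the lemma. In each copy of the cone in $N$, $N'$ and $\mathbb B$, place the window at scale $\sqrt\e$. Choose a continuous strength that vanishes unless the rescaled surface is $\tau$-close to a state on $\{\frac14\le|z|\le4\}$, and equals $1$ if it is $\tau/2$-close on $\{\frac18\le|z|\le8\}$. Use the same repulsion in $N$ and $N'$, supported away from the cones, and none in $\mathbb B$. Turning on the pinning gradually does not change the counts.

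By \eqref{mono}, solutions have bounded area ratios at all scales in the cone. As $\e\to0$, their rescalings subconverge to surfaces as in Lemma \ref{liouville}. So for small $\e$, every solution with $\chi\ge-k$ is as close as we like to a state at each window, and Lemma \ref{cut} applies.

Cutting produces three kinds of pieces. Let $X_{aa'}$ be the count for the cut manifold $N$ with states $a,a'$ at its two ends. Let $P_{ba}$ be the count for the narrow part of $\mathbb B$ with matching $b$ and state $a$. Let $Q_{a'c}$ be the count for the wide part with state $a'$ and matching $c$. Gluing along $n$ arcs lowers $\chi$ by $n$. So, up to $O(\delta^{-k})$,
\[
\D(N,\G)=\delta^{-n}\tr X,\qquad \big(\D(N',\G_{bc})\big)_{b,c}=\delta^{-2n}PXQ,\qquad G=\delta^{-n}PQ .
\]
The last equation is (H0) for $\mathbb B$. In particular $P$ and $Q$ are invertible over $\mathbb Q((\delta^{-1}))$, and
\[
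\tr\big((\delta^{-n}PQ)^{-1}\,\delta^{-2n}PXQ\big)=\delta^{-n}\tr X .
\]
Since $G^{-1}$ and $\D(N',\G_{bc})$ do not depend on $k$, this proves (H1) up to $O(\delta^{C-k})$ with $C$ independent of $k$. Now let $k\to\infty$. \qed

\section{Gluing II: cutting along an annulus}\label{s:ann}

\subsection{Thin domains}

\begin{lemma}\label{thin}
Let $Q$ be a compact connected hyperbolic surface with non-empty smooth boundary. Let $b$ be a smooth function, positive inside $Q$ and vanishing simply on $\partial Q$. For small $\e$, consider $\{|y|\le\e b\}$ in the orientable line bundle over $Q$, with metric $dy^2+\cosh^2y\,g_Q$. On this handlebody, $\D$ agrees with the Turaev--Viro sum.
\end{lemma}

\begin{proof}
The faces have $H=O(\e)$. By linear interpolation, we may assume that $b$ is a Morse function with distinct critical values and $\Delta b<0$. The rounded domain is a sublevel set of $h=\phi(y)-\e b$, where $\phi(y)=\eta\log(2\cosh(y/\eta))$. Where $\phi''\ge1$, $h$ is $2$-convex. Elsewhere $|dh|$ is close to $1$ and $\nabla^2h\ge-C\e$. So the regular sublevel sets are admissible. The critical points of $h$ are the maxima and saddles of $b$, and we apply (H0) and Proposition \ref{disk} to them.
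\end{proof}

\subsection{Test pieces}
We turn to Proposition \ref{annulus}. The \emph{neck} is the part of the slab over $\{\frac23\rho_0\le\rho\le\frac34\rho_0\}$. We take $\varphi=0$ there. Cutting in the middle of the neck divides $\Om_\e$ into an outer piece $\mathsf O$ and an inner piece $\mathsf I$.

Fix an integer $M$. For $j\le M$, let $\mathsf I_j$ be the inner piece of $\Om'_\e$, with $j$ round boundary circles that converge to the rim as $\e\to0$. For $i\le M$, let $\mathsf O_i$ be an outer piece $\{|y|\le\e\zeta_1(\rho)\}$, where $\zeta_1=1$ for $\rho\le\rho_0$ and $\zeta_1$ decreases to a simple zero at $2\rho_0$. It carries $i$ round circles converging to its rim.

We treat all unions of an outer and an inner piece together. Each piece has its own conformal factor and its own repulsion, vanishing near the neck. We choose them so that the repulsion on each union is fine.

Fix $k$, and consider solutions with $\chi\ge-k$ for uniformly small forces. They obey a bound \eqref{Lambda} independent of $\e$, and their hyperbolic mean curvature is bounded. As $\e\to0$, in the thin region they subconverge to integral varifolds supported in the plane \cite{Al}. By the constancy theorem the multiplicity $n$ is constant up to the rims. Thus for small $\e$ each solution has a locally constant \emph{sheet number} $n$. The singular part of the first variation along a rim is $n$ times length, and it is at most the limit of the boundary length. Hence
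\begin{equation}\label{tri}
n\le i\ \text{ if the outer piece is }\mathsf O_i,\qquad n\le j\ \text{ if the inner piece is }\mathsf I_j .
\end{equation}

\subsection{Pinning without torque}
Fix $K>\Lambda/\e_0$. Choose concentric annuli $W_{-K},\dots,W_K$, in order, with disjoint neighborhoods in the neck. The middle circle of $W_0$ is the cut between the pieces. Let $\psi_j$ be a radial cutoff equal to $1$ near $W_j$ and supported in its neighborhood. Put
\[
s_j(\Si)=\beta\big(\textstyle\sup_\Si\psi_j|A|\big).
\]
If $s_j>0$ and $\e$ is small, then over $W_j$ the surface consists of graphs $u_1<\dots<u_n$ of small $C^{1,\alpha}$ norm. We pin $u_i$ at height $a_i=i\e/(n+1)$ with strength $s=s_j$.

To define $w$, write the area of a graph as $\int\mathcal L(\rho,u,u_\rho,u_\theta)\,d\rho\,d\theta$. Let $\mathsf j(v)$ be the value of $\partial\mathcal L/\partial u_\rho$ on the inner side of the middle circle minus its value on the outer side. Let $P=(1-\partial_\theta^2)^{1/2}$. We require
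\begin{equation}\label{robin}
(1-s)\,\mathsf j(v)+s\,P(w-a)=0 .
\end{equation}
The linearization in $w$ at zero is a positive elliptic Fourier multiplier of order one, uniformly in $s$. So the implicit function theorem in $C^{1,\alpha}$ gives a unique small solution. It has the required values at $s=0$ and $s=1$. We record three properties.

\emph{Order.} We have $P1=1$, and $Pw\le w$ at a minimum of $w$. Let $v_1,v_2$ come from weakly ordered boundary values and heights $a_1<a_2$. The minimum of $v_2-v_1$ on the middle circle is continuous in $s$ and positive at $s=1$. Suppose it vanishes for some $s>0$. Then $v_2\ge v_1$ on the window. At a zero on the circle, $\mathsf j(v_2)\le\mathsf j(v_1)$ and $P(w_2-a_2)<P(w_1-a_1)$, contradicting \eqref{robin}. So $\tilde u_1<\tilde u_2$ inside the window whenever $s>0$.

\emph{Size.} The same maximum principle gives $|v|<\e$. By interior estimates the force is $O(\e)$ in $C^1$.

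\emph{Torque.} For a solution, the flux of the Killing field $\partial_\theta$ is the same through both ends of the window. Indeed $u=v$ near the ends. The flux of $v$ is constant on each half, and jumps in the middle by $\pm\int\mathsf j(v)w_\theta\,d\theta$. This vanishes by \eqref{robin}, since $P$ is self-adjoint and commutes with $\partial_\theta$. If $s=1$, then $w_\theta=0$ and the flux itself is zero.

By the first two properties and Section \ref{ss:pin}, we can turn on all these forces gradually without changing the count for any sheet number.

A solution with bounded curvature over an open part of the neck has curvature tending to zero on compact subsets as $\e\to0$, because the slab is thin and the force is small. So by (C2) and the choice of $K$, every solution has windows $W_i$ and $W_j$ with
\begin{equation}\label{pigeon}
i<0<j,\qquad \sup\psi_i|A|<\tfrac12,\qquad\sup\psi_j|A|<\tfrac12 .
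\end{equation}

\subsection{Clearing the central window}
Fix a small $\e$. The windows in \eqref{pigeon} depend on the solution, whereas we need to cut at $W_0$. Let $\psi(\rho)\ge0$ be smooth, and positive exactly on the gaps between consecutive windows. Add the force
\[
\sigma\,\psi\,\partial_\theta^\perp
\]
with $\sigma>0$ small. On each side of $W_0$, multiply it by a curvature cutoff depending only on that side of the neck, and equal to $1$ near the compact set of solutions found so far. The proof of Lemma \ref{compact} shows that the new solutions converge to old ones as $\sigma\to0$. So for small $\sigma$ the counts are unchanged, the cutoffs equal $1$ on solutions, and \eqref{pigeon} holds.

Apply the first variation formula for $\partial_\theta$ between $W_i$ and $W_j$. These two windows have strength $1$, so the flux through them is zero. The windows in between conserve the flux. Therefore
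\[
\sigma\int\psi\,|\partial_\theta^\perp|^2=0 ,
\]
the integral being taken between $W_i$ and $W_j$. Over the two gaps adjacent to $W_0$, the solution is thus a minimal surface of revolution. It stays away from the axis, so its curvature is bounded independently of $\e$.

If $s_0>0$, the curvature is also bounded over $W_0$. If $s_0=0$, the surface is minimal over $W_0$, so it is rotationally symmetric there by unique continuation, and again the curvature is bounded. In either case, thinness gives $\sup\psi_0|A|<\frac12$ provided $\e$ was chosen small. So \emph{every solution is pinned with strength $1$ at $W_0$}, and Lemma \ref{cut} applies.

\subsection{Proof of Proposition \ref{annulus}}
Let $L_n$ be the count for an outer piece with $n$ pinned sheets, and $R_n$ the count for an inner piece. In both we include only surfaces with $\sup\psi_0|A|<\frac12$. For each union, the solutions with sheet number $n$ have count $L_nR_n+O(\delta^{-k})$.

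Write $L_n(x^i)=L_n(\mathsf O_i)$ and $R_n(x^j)=R_n(\mathsf I_j)$, and extend linearly to polynomials of degree at most $M$. By \eqref{tri}, we may take these to be zero on polynomials of degree less than $n$. They lie in $\Z[[\delta^{-1}]]$, because the pieces $\mathsf O_i$ and $\mathsf I_j$ are solid tori in which all boundary curves are essential. The series $L_n(\mathsf O)$ and $R_n(\mathsf I)$ have degree at most $n+|\G|$.

The union $\mathsf O_i\cup\mathsf I_j$ is a thin solid torus. By Lemma \ref{thin} and \eqref{orth}, the matrix $\big(\sum_nL_n(U_i)R_n(U_j)\big)_{i,j\le M}$ is the identity modulo $\delta^{-k}$. It is the product of a lower triangular matrix and an upper triangular one. So modulo $\delta^{-k}$ both factors are diagonal, and
\[
L_n(U_n)R_n(U_n)=1 .
\]
The union $\mathsf O_i\cup\mathsf I$ is a thin ball, and $\mathsf O\cup\mathsf I_j$ is $\Om'_\e$. Hence, for $n\le M$,
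\[
U_n(\delta)=L_n(U_n)R_n(\mathsf I),\qquad \D(\Om'_\e,\G\cup U_n(c))=L_n(\mathsf O)R_n(U_n).
\]
Multiplying these gives
\[
U_n(\delta)\,\D(\Om'_\e,\G\cup U_n(c))=L_n(\mathsf O)R_n(\mathsf I).
\]
All errors are $O(\delta^{2M+|\G|-k})$. The right side is the count in $\Om_\e$ with sheet number $n$. Since $M$ and then $k$ are arbitrary, this proves the second assertion of the proposition.

By the area bound, solutions in $\Om_\e$ with $\chi\ge-k$ have sheet number at most some $n_0(k)$. So the terms with $n>n_0(k)$ are $O(\delta^{-k})$, and summing over $n$ gives (H2). \qed

\section{The local count near a stable surface}\label{s:local}

Let $F$ be a closed connected embedded minimal surface with $\chi(F)<0$ whose two-sided cover is strictly stable. Graphs of the first eigenfunction foliate a punctured neighborhood of $F$ by strictly mean convex surfaces (compare the squeezing maps in \cite{KLS}). So $F$ is the only closed minimal surface in this neighborhood.

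For a fine repulsion, solutions in this neighborhood with bounded area and $\chi\ge-k$ converge to multiples of $F$ as $\mu\to0$. Those close to $mF$ form a compact open set by Lemma \ref{compact}. Let $\mathcal W_m(F)$ be their count. By the same lemma, it is independent of the repulsion, and is constant along paths of metrics for which $F$ stays minimal with strictly stable two-sided cover.

\begin{prop}\label{weight}
$\mathcal W_m(F)=U_m(\delta)^{\chi(F)}$.
\end{prop}

\begin{proof}
In Fermi coordinates the metric is $dy^2+g_y$, and minimality says that the area form of $g_y$ is stationary at $y=0$. Such metrics form a path connected set. It contains a hyperbolic metric $dy^2+\cosh^2y\,g_F$. Multiplying by $e^{\lambda y^2}$, with $\lambda$ large, keeps $F$ strictly stable along a path. So we may assume that the metric is this hyperbolic one.

Apply Proposition \ref{annulus} to $\Om_\e=\{|y|\le\e\}$, with a small disk in $F$. The solutions of sheet number $m$ are those counted by $\mathcal W_m(F)$. The drilled domain is a thin domain over $F$ minus a disk. By Lemma \ref{thin} and \eqref{ibundle},
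\[
\mathcal W_m(F)=U_m(\delta)\cdot U_m(\delta)^{\chi(F)-1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{inv}]
We show that $Z=\D$ for bumpy $g$.

There are only finitely many connected embedded minimal surfaces with boundary in $\G$ and with given bounds on area and topology. Otherwise a sequence of them would converge and produce a Jacobi field on the limit or on its two-sided cover. For convergence with multiplicity, this is \cite[Theorem 2.3]{Sh}; the index is bounded by \cite{EM}. With \eqref{GB}, this gives the finiteness statement.

Fix $k$, and choose a fine repulsion whose boxes are very small compared with the geometry of the finitely many minimal surfaces that can occur below. Let $\mu\to0$. As in Lemma \ref{compact}, solutions with $\chi\ge-k$ subconverge to disjoint unions of minimal surfaces with multiplicities.

Let $F$ be a multiple component of such a limit. It is closed. Away from finitely many points, the solutions are ordered graphs over $F$. The repulsion pushes the top sheet up and the bottom sheet down. So their difference $v>0$ is a supersolution of operators converging to the scalar Jacobi operator of $F$. Testing with $\phi^2/v$, and using that points have zero capacity, shows that this operator is non-negative. Thus the two-sided cover of $F$ is stable, and strictly so by bumpiness. The limit is therefore a configuration.

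For small $\mu$ the solution set splits according to the nearby configuration. Near a given configuration no box sees two different components, so the problem is a product. On a component of multiplicity one the convergence is smooth and the repulsion vanishes, so it contributes $(-1)^{\ind}\delta^\chi$. A multiple component has index zero and contributes $U_m(\delta)^{\chi}$, by Proposition \ref{weight}. Hence $\D=Z$, and the invariance of $\D$ completes the proof.
\end{proof}

\section{Proof of the main theorem}\label{s:main}

We shrink $N$ through admissible domains, using Morse theory for a maximum of distance functions (cf.\ \cite{GR}).

\subsection{The function}
Extend $N$ to a complete convex cocompact manifold. Choose finitely many half-spaces in $\mathbb H^3$, disjoint from the convex hull of the limit set, whose translates cover the domain of discontinuity at infinity. These translates form a locally finite family. Let $h_i$ be the signed distances to their boundary planes, positive in the half-spaces, and let $h=\max h_i$.

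In the quotient, $\{h\le0\}$ is a compact convex domain. It is joined to $N$ through convex domains, by intersecting the sets $\{h\le s\}$ with metric neighborhoods of $N$. If the convex core is a manifold with totally geodesic boundary, we may use its boundary planes instead. The level sets of $h_i$ have
\[
H=2\tanh h_i>-2 .
\]

Call $p$ \emph{antipodal} if two active functions have opposite gradients at $p$. Such a point is the midpoint of the common perpendicular of two planes, so there are finitely many in the quotient. At each one, choose such a pair $h_1,h_2$, and add to both a small bump function that is constant near $p$. Then only $h_1$ and $h_2$ are active near $p$, and no new antipodal point arises.

Outside arbitrarily small neighborhoods of the antipodal points, Lemma \ref{round} applies to $h_\eta$. The sum defining $h_\eta$ converges for small $\eta$, because the number of planes grows at most exponentially with distance. The conclusion of the lemma is $C^2$-open, so we may perturb $h_\eta$ there to a Morse function with distinct critical values. Its regular level sets have $H>-2$, and its critical points are $2$-convex, hence of index $0$ or $1$. As the level decreases, $\D$ changes by (H0) or (H1) at these points, by Theorem \ref{ball} and Proposition \ref{disk}.

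\subsection{Passing an antipodal point}
Use coordinates $(\rho,\theta,y)$ based on the bisector of the two planes, with $p$ at the origin. Near $p$,
\[
\{h\le h(p)+s\}=\{|y|\le b_s(\rho)\},\qquad b_0=\tfrac\gamma2\rho^2+O(\rho^4),
\]
where $b_s$ increases with $s$ and $\rho$. Here $\gamma<1$ is the hyperbolic tangent of the distance from $p$ to either plane.

A graph $y=b(\rho)$ with $b$ and $\nabla b$ small and $\nabla^2b$ bounded has $H=-\Delta b+o(1)$. Fix $\gamma'\in(\gamma,1)$ and small radii $\rho_0\ll\rho_1$. Smoothing $\frac{\gamma'}2(\rho-2\rho_0)_+^2$ gives a non-decreasing function $b^*$ that vanishes for $\rho\le\rho_0$, exceeds $b_0$ near $\rho_1$, and has a graph with $H>-2$. Choose $s_0>0$ so that $b^*>b_{s_0}$ near $\rho_1$. These choices are made before $\eta$ is chosen.

For levels within $s_0$ of $h(p)$, we replace the sublevel sets over $\rho\le\rho_1$ by the domains $\{|y|\le b\}$ with the following profiles.
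\begin{enumerate}
\item Take $b=\min(b_{s_0},b^*+\lambda)$, and decrease $\lambda$ from a large value to $\e$.
\item Replace $b^*+\e$ by $b^*+\e\zeta$. This removes a $2$-handle.
\item Take $b=\min(b_s,b^*+\e\zeta)$, and lower $s$ from $s_0$ to $-s_0$.
\item Take $b=\min(b_{-s_0},b^*+\e\zeta+\lambda)$, and increase $\lambda$ until $b=b_{-s_0}$.
\end{enumerate}
Near $\rho_1$ each profile equals the appropriate $b_s$, so these domains fit together with the sublevel sets outside. In (1) the profile is positive. In (3) and (4) it has a single zero, at a positive radius, where all active branches have positive derivative. So (1), (3) and (4) are deformations that are admissible near $p$. Step (2) is the situation of Proposition \ref{annulus}, once the multicurve has been isotoped off the two faces over $\rho\le\rho_1$. So $\D$ changes by (H2), and the series converges.

\subsection{Conclusion}
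For low enough levels the domain is empty. We have therefore dismantled $N$ by removing finitely many handles of index at most $2$, in a way independent of $\G$. At each step $\D$ obeys the corresponding rule of Section \ref{s:tv}. So the Turaev--Viro sum of this decomposition converges to $\D(N,\G)$, which equals $Z(N,g,\G)$ by Section \ref{s:local}. This proves Theorem \ref{main}. \qed

Suppose that the convex core is glued from congruent regular truncated tetrahedra. By symmetry, the distance to the boundary is realized within each tetrahedron, and the antipodal points are the midpoints of the edges. They all occur at the first critical level. So the $2$-handles are dual to the edges, which gives \eqref{statesum}, summed one edge at a time.

\section{Applications}\label{s:app}

\subsection{Explicit counts}
A Fuchsian manifold contains exactly one closed minimal surface. Theorem \ref{inv} therefore gives the following constraint, however many minimal surfaces there are.

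\begin{coro}
For a bumpy metric close to any quasi-Fuchsian metric on $S\times[0,1]$ with strictly convex boundary, $Z=\sum_{m\ge0}U_m(\delta)^{\chi(S)}$.
\end{coro}

Next let $N$ be the exterior of Thurston's knotted Y in $\mathbb S^3$ \cite{Th}. Its convex core is glued from two regular truncated tetrahedra, with one edge and four faces, and is bounded by a surface $F$ of genus two. Only even colors are admissible, so \eqref{statesum} becomes
\[
Z=\sum_{m\ge0}U_{2m}(\delta)\,\frac{\Tet(2m)^2}{\Theta(2m)^4}.
\]
Put $x=\delta^{-2}$. The $m$th term begins with $x^m$. The term $m=1$ is $x(1-3x)^2(1-x)^{-1}(1-2x)^{-2}$, and the term $m=2$ is $x^2+x^3+\cdots$. Thus $Z=1+x-2x^3+\cdots$.

For nearby metrics $F$ persists, and by the maximum principle it is disjoint from all other closed minimal surfaces. Dividing by its contribution $\sum_mU_m(\delta)^{-2}=1+x+x^2+3x^3+\cdots$ gives the count of the remaining configurations:
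\[
1-\delta^{-4}-4\delta^{-6}+\cdots .
\]
The first nonconstant term is what one expects from a single index one Heegaard surface of genus three. Every closed surface in $N$ is orientable, so the next term gives:

\begin{coro}
For a bumpy metric close to the hyperbolic one on the exterior of the knotted Y, either there is a second embedded minimal surface of genus two, or the embedded minimal surfaces of genus four and odd index outnumber those of genus four and even index by exactly four.
\end{coro}

\subsection{How far does the formula extend?}
Some hypothesis that bounds area is needed. Every $3$-manifold has an open set of metrics with embedded minimal tori of unbounded area \cite{CM}, and for these \eqref{Z} is not defined.

For closed hyperbolic manifolds, Theorem \ref{inv} gives an invariant but we have not computed it. The proof of Theorem \ref{main} needs a boundary from which to start, and the complement of a ball is not admissible. We also do not claim that every convergent Turaev--Viro sum of $N$ equals $Z$, only those produced by Section \ref{s:main}.

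Horospheres have $H=-2$ when seen from outside, so cusps are exactly the borderline case of our method. In view of \cite{FK,GV}, we expect the following.

\begin{conj}
For a cusped hyperbolic $3$-manifold of finite volume, the series \eqref{Z} over closed configurations, with $\delta=q^{1/2}+q^{-1/2}$, is the 3D index at the trivial peripheral class, up to the conventions for non-trivial mod $2$ homology classes.
\end{conj}

\end{document}
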